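\documentclass{amsart}
\usepackage{a4wide,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sp}{\mathbb S^3}
\newcommand{\nks}{\mathbb S^3\times\mathbb S^3}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathbf b}
\newcommand{\cc}{\mathbf c}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Hyperbolic Lagrangian submanifolds of $\nks$]{Embedded hyperbolic Lagrangian submanifolds of the nearly K\"ahler $\nks$ from two-bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the homogeneous nearly K\"ahler $\nks$ contains closed embedded Lagrangian submanifolds which are diffeomorphic to hyperbolic $3$-manifolds. Every hyperbolic two-bridge knot gives an infinite sequence of them, and we determine their diffeomorphism types: they are cyclic covers of explicit Dehn fillings of a link complement in $\R P^3$. The examples lie in infinitely many commensurability classes and include rational homology spheres.
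\end{abstract}
\maketitle

\section{Introduction}

An almost Hermitian manifold is nearly K\"ahler if the covariant derivative of its almost complex structure is skew-symmetric. In dimension six there are four simply connected homogeneous examples which are not K\"ahler, namely $\mathbb S^6$, $\nks$, $\C P^3$ and the flag manifold of $\C^3$ (\cite{Butruille}). Their Lagrangian submanifolds are minimal and orientable (\cite{SS}), and they are the links of the coassociative cones in the associated $G_2$-cones (see \cite{LS}, \cite{Aslan}).

Many such submanifolds have been constructed. We refer to \cite{Lotay} for $\mathbb S^6$, to \cite{Storm} for the flag manifold, to \cite{Aslan} and \cite{LV} for $\C P^3$, and to the survey \cite{Anarella}. In $\nks$, the first examples appeared in \cite{SS} and \cite{MS}. Those which are totally geodesic, have constant curvature or have constant angle functions were classified in \cite{ZDHVW}, \cite{DVW} and \cite{BMVV2}. Bekta\c s, Moruz, Van der Veken and Vrancken \cite{BMVV} then described locally all Lagrangian submanifolds whose projection on the first factor has rank at most two. These are foliated by curves lying over a minimal surface in $\Sp$.

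The underlying global question is which closed $3$-manifolds occur. The closed examples in the papers above have a continuous symmetry or are fibred by circles. A closed hyperbolic manifold has neither property, so these methods cannot reach it. In the K\"ahler case there is even an obstruction: by a theorem of Viterbo and Eliashberg (\cite[Section 1.7]{EGH}), no closed hyperbolic $3$-manifold embeds as a Lagrangian submanifold of a Fano threefold. To our knowledge, no closed embedded hyperbolic example was known in any strictly nearly K\"ahler $6$-manifold.

In this paper we construct such examples in $\nks$. A hyperbolic two-bridge knot determines a link $\Lambda$ of great circles in $\Sp$ (\cite{Walsh}). We write down a multivalued infinitesimal Lagrangian deformation of $\{1\}\times\Sp$ with logarithmic singularities along $\Lambda$ (Lemma \ref{jacobi}). Its graph winds many times around $\Lambda$, and it can be closed up by attaching one solid torus for each component. Each solid torus is half of a totally geodesic member of the family studied in \cite{BMVV}. We perturb the result to an embedded Lagrangian submanifold (Proposition \ref{exact}) and identify it as a cyclic cover of a long Dehn filling (Proposition \ref{top}). The main results are stated in Section \ref{conclusion}.

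The shape of the construction is suggested by Lawson's minimal surfaces of high genus \cite{Lawson}, by the desingularisations of Kapouleas \cite{Kap} and by the helicoidal surfaces of Traizet and Weber \cite{TW}. Gluing was applied to special Lagrangian cones by Haskins and Kapouleas \cite{HK}. Proving a uniform weighted estimate by blow-up, as we do, is a standard technique. The linearised Lagrangian condition is studied in \cite{McLean} and \cite{LS}.

\section{Preliminaries}\label{prelim}

We regard $\Sp$ as the group of unit quaternions. We write $i,j,k$ for the imaginary units of $\mathbb H$ and, as in \cite{BMVV}, $I$ for that of $\C$. On $X=\nks$ consider the $\im\mathbb H$-valued forms $\alpha=p^{-1}dp$ and $\beta=q^{-1}dq$. The nearly K\"ahler metric is $g$, and the fundamental form is a nonzero constant multiple of $\omega$, where
\begin{equation}\label{structure}
g=\tfrac43\big(|\alpha|^2+|\beta|^2-\langle\alpha,\beta\rangle\big),\qquad
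\omega=\langle\alpha\wedge\beta\rangle=\sum_{a=1}^3\alpha_a\wedge\beta_a .
\end{equation}
A $3$-dimensional submanifold is Lagrangian if $\omega$ vanishes on it. From $d\alpha_1=-2\alpha_2\wedge\alpha_3$ and the analogous equations we get
\begin{equation}\label{domega}
d\omega=2\sum_{\rm cyclic}(\alpha_1\wedge\beta_2\wedge\beta_3-\alpha_2\wedge\alpha_3\wedge\beta_1).
\end{equation}
The maps $(p,q)\mapsto(q_1pq_3^{-1},q_2qq_3^{-1})$, with $q_1,q_2,q_3\in\Sp$, preserve $g$ and $\omega$. The map $(p,q)\mapsto(p^{-1},qp^{-1})$ preserves $g$ and changes the sign of $\omega$.

The form $d\omega$ is a constant multiple of the real part of the complex volume form of an $SU(3)$-structure. Hence a $3$-plane $\Pi$ on which $\omega$ and $d\omega$ vanish is special Lagrangian. For such a plane, $V\mapsto v=\iota_V\omega|_\Pi$ is a homothety from $\Pi^\perp$ to $\Pi^*$. Moreover, $\Pi$ has a unique orientation such that
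\begin{equation}\label{star}
\iota_Vd\omega|_\Pi=\kappa\,{*v}\qquad\text{for all }V\in\Pi^\perp,
\end{equation}
where $\kappa>0$ is a fixed constant (see \cite{McLean}, \cite{LS}).

Let $L\subset X$ be a closed $3$-dimensional submanifold. For a normal field $V$ and a $3$-form $\varphi$ on $L$, put $e_V=\exp V:L\to X$ and
\[
\mathcal F(V,\varphi)=\big(e_V^*\omega+d^*\varphi,\ e_V^*d\omega-\varphi\big),
\]
where $d^*$ is the codifferential of the induced metric on $L$.

\begin{lemma}\label{aux}
If $(V,\varphi)$ is smooth and $\mathcal F(V,\varphi)=0$, then $\varphi=0$ and $e_V^*\omega=0$.
\end{lemma}
\begin{proof}
Differentiating the first component and using the second gives $\varphi+dd^*\varphi=0$. Taking the $L^2$-product with $\varphi$ gives $\varphi=0$.
\end{proof}

With $v=\iota_V\omega|_L$, the linearisation of $\mathcal F$ at the origin is
\begin{equation}\label{D}
D(V,\varphi)=\big(dv+\iota_Vd\omega|_L+d^*\varphi,\ d(\iota_Vd\omega|_L)-\varphi\big).
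\end{equation}
If $L$ is Lagrangian, then by \eqref{star} the principal part of $D$ is
\begin{equation}\label{D0}
D_0(v,\varphi)=(dv+d^*\varphi,\ \kappa\, d{*v}),
\end{equation}
which is elliptic. Hence $D$ is elliptic whenever $\omega|_L$ and $d\omega|_L$ are small. Solutions of $D_0(v,\varphi)=0$ are annihilated by the Hodge Laplacian.

The fibre $F=\{1\}\times\Sp$ is Lagrangian. We identify a normal field $V$ along $F$ with the function $x=\alpha(V):\Sp\to\im\mathbb H$. By \eqref{structure}, the first variation of $\omega|_F$ is $\langle dx\wedge\beta\rangle$.

\begin{lemma}\label{kernel}
If $D(V,\varphi)=0$ on $F$, then $\varphi=0$ and $x$ is constant.
\end{lemma}
\begin{proof}
As in Lemma \ref{aux} we get $\varphi=0$ and $\langle dx\wedge\beta\rangle=0$. Let $e_1,e_2,e_3$ be the frame dual to $\beta_1,\beta_2,\beta_3$, so that $[e_a,e_b]=2\sum_c\epsilon_{abc}e_c$. The equation says that $e_ax_b=e_bx_a$, and its exterior derivative says that $\sum_a e_ax_a=0$. Therefore
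\[
\sum_ae_ae_ax_b=\sum_ae_ae_bx_a=\sum_a[e_a,e_b]x_a=2\sum_{a,c}\epsilon_{abc}\,e_cx_a=0 .
\]
So $x$ is harmonic, hence constant.
\end{proof}

We call a $3$-manifold hyperbolic if its interior has a complete metric of curvature $-1$ and finite volume. We shall use the following known results.
\begin{itemize}
\item[(T1)] Let $m$ be odd and $\ell$ coprime to $m$. The maps $(z_1,z_2)\mapsto(e^{2\pi i/m}z_1,e^{2\pi i\ell/m}z_2)$ and $(z_1,z_2)\mapsto(\bar z_1,\bar z_2)$ generate a dihedral group acting on $\Sp$. The quotient is a $3$-sphere and the branch set is the two-bridge knot $K_{\ell/m}$. Its preimage is the orbit of the real great circle (see \cite[Section 3]{Walsh}). The complement of $K_{\ell/m}$ is hyperbolic if $\ell\not\equiv\pm1\pmod m$ (\cite{Menasco}), and every hyperbolic two-bridge knot is of this form.
\item[(T2)] A compact orientable $3$-manifold $E$ with nonempty boundary which has a hyperbolic finite cover is hyperbolic. After excluding finitely many slopes on each boundary torus, every Dehn filling of $E$ is hyperbolic and has smaller volume than $E$. These volumes tend to that of $E$ when all slopes tend to infinity (\cite{Th1}, \cite{Th2}).
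\item[(T3)] The volumes of the hyperbolic $3$-manifolds in one commensurability class form a discrete closed subset of $\R$ (\cite{Borel}).
\end{itemize}

\section{Results}\label{results}

Throughout this section we fix an odd integer $m\ge5$ and an integer $\ell$ coprime to $m$, with $\ell\not\equiv\pm1\pmod m$. Constants $C$ may depend on $m$ and $\ell$, but not on the parameter $M$ introduced below.

\subsection{Elementary properties of a dihedral great circle link}

Put $\bb=e^{i\pi(\ell+1)/m}$ and $\cc=e^{i\pi(\ell-1)/m}$, and define isometries of $X$ by
\begin{align*}
R_\theta(p,q)&=(e^{i\theta/2}pe^{i\theta/2},\,qe^{i\theta/2}),&
\rho(p,q)&=(\cc p\cc^{-1},\,\bb q\cc^{-1}),\\
\sigma(p,q)&=(j^{-1}p^{-1}j,\,j^{-1}qp^{-1}j),&
\tau(p,q)&=(kpk^{-1},\,kqk^{-1}).
\end{align*}
The maps $R_\theta$, $\theta\in\R/4\pi\Z$, form a free circle action which commutes with $\rho$ and $\sigma$. The map $\rho$ has order $m$. The maps $\sigma$ and $\tau$ are commuting involutions with $\sigma\rho\sigma=\tau\rho\tau=\rho^{-1}$. The map $\sigma$ changes the sign of $\omega$ and the other three preserve it.

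The maps $\rho,\sigma,\tau$ preserve $F\cong\Sp$, and we use the same letters for their restrictions. On $w=z_1+z_2j\in\Sp$, the maps $\rho$ and $\sigma$ are the two maps in (T1). In particular, the group generated by $\rho$ acts freely on $X$.

For $\theta\in\R/4\pi\Z$, $w\in\Sp$ and $y\in\R j+\R k$ with $|y|<\pi/2$, put
\[
\Phi(\theta,y,w)=R_\theta(e^y,we^{y/2}).
\]
Then $\Phi$ is a double covering of the open set $\{(p,q):p\notin\R j+\R k\}$, with deck transformation $(\theta,y,w)\mapsto(\theta+2\pi,y,-w)$. In these coordinates the circle action is translation in $\theta$. Writing $\hat y=kyk^{-1}$, we have
\begin{equation}\label{actions}
\rho(\theta,y,w)=(\theta,\cc y\cc^{-1},\rho w),\quad
\sigma(\theta,y,w)=(\theta,\hat y,\sigma w),\quad
\tau(\theta,y,w)=(-\theta,\hat y,\tau w).
\end{equation}
We set $x=\theta i+y$ and $\nu=w^{-1}dw$.

\begin{lemma}\label{normalform}
Along $y=0$ we have $g=|dx|^2+\frac43|\nu|^2$. The forms
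\[
\omega-\langle dx\wedge\nu\rangle\qquad\text{and}\qquad d\omega-d\langle dx\wedge\nu\rangle+\tfrac32\,dx_1\wedge dx_2\wedge dx_3
\]
are finite sums of terms $y_a\,dx_b\wedge\vartheta$, where the forms $\vartheta$ are smooth and independent of $\theta$.
\end{lemma}
\begin{proof}
At $\theta=0$, $y=0$ we have $\alpha=dx$ and $\beta=\nu+\frac12dx$. Inserting this in \eqref{structure} and \eqref{domega} gives the metric and shows that both forms vanish there. They do not depend on $\theta$, so they vanish along $y=0$. They also restrict to zero on each slice $x=\mathrm{const}$, because such a slice is a Lagrangian fibre $\{p\}\times\Sp$. Thus each of their terms contains a factor $dx_b$.
\end{proof}

Write $w=A+kB$ with $A,B\in\R+\R j$, and identify $\R+\R j$ with $\C$ by $j\mapsto I$. Then $\sigma(A,B)=(A,-B)$ and $\tau(A,B)=(\bar A,\bar B)$. The circle $\gamma_0=\{B=0\}=\{e^{jt}\}$ is the real great circle. We define
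\[
\gamma_a=\rho^a\gamma_0,\qquad B_a=B\circ\rho^{-a},\qquad \Lambda=\bigcup_{a\in\Z_m}\gamma_a .
\]

The fixed set of $\sigma$ in $X$ is the sphere $W=\{(jq^{-1}j^{-1}q,\,q):q\in\Sp\}$. It is totally geodesic, and it is Lagrangian because $\sigma^*\omega=-\omega$. The first projection makes it a circle bundle over the great sphere $j^\perp$. In coordinates, $W$ is given by $y\in\R k$, $w\in\gamma_0$. Let $H=\{(p,q)\in W:\langle p,k\rangle\le0\}$.

\begin{lemma}\label{wings}
The spheres $\rho^aW$, $a\in\Z_m$, are pairwise disjoint, and so are the circles $\gamma_a$. The set $H$ is a solid torus, parametrised by $\Phi(\theta,\lambda k,e^{jt})$ with $-\pi/2\le\lambda\le0$. On each torus $\lambda=\mathrm{const}>-\pi/2$, a straight segment with increments $(\Delta\theta,\Delta t)=(2\pi,\pi)$ is a meridian of $H$.
\end{lemma}
\begin{proof}
The sphere $\rho^aW$ is the fixed set of $\rho^a\sigma\rho^{-a}=\rho^{2a}\sigma$. A common point of $\rho^aW$ and $\rho^{a'}W$ is therefore fixed by $\rho^{2(a-a')}$, which forces $a=a'$. Also $\gamma_a\subset\rho^aW$. The set $H$ is a circle bundle over a hemisphere. At $\lambda=-\pi/2$, the formula for $\Phi$ gives its core
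\[
\Phi(\theta,-\tfrac\pi2k,e^{jt})=(-k,\ e^{j(t-\theta/2)}e^{-k\pi/4}).
\]
So the curves $t-\theta/2=\mathrm{const}$ collapse to points of the core. They close up after the increment $(2\pi,\pi)$, by the deck transformation.
\end{proof}

On $\Sp\setminus\Lambda$ we now define
\[
P=\prod_{a\in\Z_m}B_a,\qquad Y=\sum_{a\in\Z_m}\log|B_a|\;\cc^ak\cc^{-a},\qquad x_0=(\arg P)\,i+Y .
\]
The function $x_0$ is multivalued, but $dx_0$ is well defined. The next lemma says that $x_0$ is an infinitesimal Lagrangian deformation of $F\setminus\Lambda$.

\begin{lemma}\label{jacobi}
We have $\langle dx_0\wedge\nu\rangle=0$. Moreover,
\begin{align*}
(P,Y)\circ\rho&=(P,\cc Y\cc^{-1}),&(P,Y)\circ\sigma&=(-P,\hat Y),\\
(P,Y)\circ\tau&=(\bar P,\hat Y),&(P,Y)(-w)&=(-P,Y)(w).
\end{align*}
\end{lemma}
\begin{proof}
We have $\nu=\bar A\,dA+\bar B\,dB+k\mu$ with $\mu=A\,dB-B\,dA$. Since $kj=-i$, this gives $\langle\nu,k\rangle=\re\mu$ and $\langle\nu,i\rangle=-\im\mu$. For $x'=(\arg B)\,i+\log|B|\,k$ it follows that
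\[
\langle dx'\wedge\nu\rangle=\re\Big(\frac{dB}{B}\wedge\mu\Big)=\re(dA\wedge dB)=\tfrac12\,d\langle\nu,k\rangle .
\]
Now $x_0=\sum_a\cc^a(x'\circ\rho^{-a})\cc^{-a}$ and $(\rho^{-a})^*\nu=\cc^{-a}\nu\cc^a$. Hence
\[
\langle dx_0\wedge\nu\rangle=\tfrac12\,d\Big\langle\nu,\sum_a\cc^{2a}k\Big\rangle=0,
\]
because $\cc^2$ is an $m$-th root of unity different from $1$. The symmetries follow from $B_a\circ\rho=B_{a-1}$, $B_a\circ\sigma=-B_{-a}$ and $B_a\circ\tau=\bar B_{-a}$, together with the fact that $m$ is odd.
\end{proof}

\subsection{From the link to an almost Lagrangian submanifold}

Let $M$ be a large odd integer and put $\eps=2/M$. We start from the $M$-sheeted graph of $\eps x_0$,
\begin{equation}\label{graph}
e^{I\theta/\eps}=\frac{P(w)}{|P(w)|},\qquad y=\eps Y(w).
\end{equation}
To describe it near $\gamma_0$, set
\[
t=\arg A,\qquad u=e^{\langle Y,k\rangle}\frac{P}{|P|},\qquad s_0=\langle Y,j\rangle .
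\]
Near $\gamma_0$, the function $u$ is $B$ times a smooth nowhere vanishing function, and $s_0$ is smooth. As $s_0\circ\sigma=-s_0$, we have $s_0=0$ on $\gamma_0$. Choose $0<u_0<1$ so small that $(t,u)$ are coordinates on a neighbourhood of the closure of the tube $T_0=\{|u|<u_0\}$ around $\gamma_0$, and that the tubes $T_a=\rho^aT_0$ have disjoint closures. Write
\[
y=sj+\lambda k,\qquad \zeta=\lambda+I\theta .
\]
Over $T_0$, the equations \eqref{graph} read $u=e^{\zeta/\eps}$, $s=\eps s_0(t,u)$. We replace them by
\begin{equation}\label{cut}
u=\chi(\lambda/\eps-3\log\eps)\,e^{\zeta/\eps},\qquad s=\eps s_0(t,u),
\end{equation}
where $\chi$ is a fixed smooth nondecreasing function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. This changes nothing where $|u|\ge e\eps^3$. For $\lambda\le3\eps\log\eps$ it gives $u=s=0$, which is a part of the solid torus $H$. Over $T_a$ we take the image of \eqref{cut} under $\rho^a$.

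Since $M$ is odd, Lemma \ref{jacobi} shows that the resulting set is invariant under the deck transformation. Let $L=L_M$ be its image under $\Phi$, together with the cores of the solid tori $\rho^aH$. By Lemma \ref{wings}, $L$ is a closed embedded submanifold of $X$. It is connected, because $\arg P$ increases by $2\pi$ along a meridian of $\gamma_0$.

By \eqref{actions} and Lemma \ref{jacobi}, $L$ is invariant under the finite group $G$ generated by
\[
\rho,\qquad\tau,\qquad\sigma'=R_{\pi\eps}\,\sigma .
\]
Note that $\sigma'^2=R_{2\pi\eps}$, and that over $T_0$
\begin{equation}\label{glide}
\sigma'(t,u,s,\zeta)=(t,-u,-s,\zeta+I\pi\eps).
\end{equation}
For $\psi\in G$ we define $\sgn\psi=\pm1$ by $\psi^*\omega=(\sgn\psi)\,\omega$. Thus $\sgn\sigma'=-1$.

Define $r=\min_a|B_a(w)|$ on $L$, with $r=0$ on the cores, and let $\delta=r+\eps$. Over $T_0$, $r$ is comparable to $|u|$. The function $\delta$ is $G$-invariant, and it is the local length scale of $L$.

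\begin{lemma}\label{limits}
Let $M_n\to\infty$ and $\xi_n\in L_{M_n}$. After passing to a subsequence and applying powers of $\rho$, one of the following cases occurs. In each case the convergence is smooth on compact sets.
\begin{enumerate}
\item $r(\xi_n)$ has a positive limit. Then each sheet of $L_{M_n}$, translated by a suitable $R_\theta$, converges locally to $F\setminus\Lambda$.
\item $r(\xi_n)\to0$ and $r(\xi_n)/\eps\to\infty$. After dilation by $1/\delta(\xi_n)$, the translated sheets converge locally to a flat $\R^3$ minus a line. The ratio $\delta/\delta(\xi_n)$ becomes comparable to the distance to this line.
\item $r(\xi_n)/\eps$ has a finite positive limit. After dilation by $1/\eps$, the limit is $\R\times\C$, with coordinates $(t',\eta)$ and metric
\[
\tfrac43\,dt'^2+(1+\kappa_0e^{2\re\eta})|d\eta|^2,\qquad\kappa_0>0 .
\]
The ratio $\delta/\eps$ becomes comparable to $1+e^{\re\eta}$, and $\sigma'$ converges to $\eta\mapsto\eta+I\pi$.
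\item $r(\xi_n)/\eps\to0$. After dilation by $1/\eps$, the limit is a flat $\R^3$, on which $\sigma'$ converges to a translation, and $\delta/\eps\to1$.
\end{enumerate}
In all four cases, after dilation of $X$ by $1/\eps$ about $\xi_n$, a subsequence of the submanifolds $L_{M_n}$ converges with multiplicity one to a properly embedded submanifold of $\R^6$.
\end{lemma}
\begin{proof}
On $\Sp\setminus\Lambda$ we have $|\nabla^hx_0|\le C_hr^{-h}$ for $h\ge1$, and $|Y|\le C(1+|\log r|)$. This gives (1) and (2). It also shows that in these two cases the limit at scale $\eps$ is a family of parallel planes at distance $2\pi$ from each other.

In the other cases we may assume that $\xi_n$ lies over $T_0$ or on the core of $H$. In case (3), translate by $R_{2\pi\eps}$ repeatedly until $\theta(\xi_n)=O(\eps)$, and substitute
\[
t=t(\xi_n)+\eps t',\qquad u=\eps u',\qquad s=\eps s',\qquad\zeta=\eps(\log\eps+\eta).
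\]
On compact sets, \eqref{cut} becomes $u'=e^\eta$, $s'=O(\eps)$. Since $y\to0$, Lemma \ref{normalform} shows that the dilated metric tends to $\frac43dt'^2+\kappa_0|du'|^2+ds'^2+|d\eta|^2$. The statement about $\sigma'$ follows from \eqref{glide}.

In case (4), the functions $u/\eps$ and $s/\eps$ in \eqref{cut} tend to zero with all their derivatives in the variables $(t/\eps,\zeta/\eps)$. So the limit is a tangent plane of $W$. The map $\sigma$ fixes $W$ pointwise, and $R_{\pi\eps}$ converges to a translation along this plane.

Finally, the part of $L$ over $T_0$ is a single graph over the variables $(t,\zeta)$, and the spheres $\rho^aW$ are disjoint. This gives multiplicity one in cases (3) and (4).
\end{proof}

By Lemma \ref{limits}, there is a constant $c_0>0$ such that the balls $B(\xi,c_0\delta(\xi))\subset L$, dilated by $1/\delta(\xi)$, have bounded geometry in $X$, uniformly in $\xi$ and $M$. For a tensor field $S$ on $L$ we put
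\[
\|S\|_{h,a}=\sup_{\xi\in L}\ \delta(\xi)^a\,\|S\|_{C^{h,1/2}(B(\xi,c_0\delta(\xi)))}.
\]
Here the values of $S$ are measured with $g$, while derivatives and H\"older quotients are taken on the scale $\delta(\xi)$. For example, the first derivative enters as $\delta(\xi)|\nabla S|$.

\begin{lemma}\label{error}
On $L$, the forms $\omega|_L$, $d\omega|_L$, $\delta\nabla(\omega|_L)$ and $\delta\nabla(d\omega|_L)$ are bounded by $C\eps^2|\log\eps|/\delta$. In particular,
\[
\|\mathcal F(0,0)\|_{0,3/2}\le C\eps^2|\log\eps| .
\]
\end{lemma}
\begin{proof}
Consider first the part where $L$ is given by \eqref{graph}. There $\langle dx\wedge\nu\rangle$ and its exterior derivative restrict to zero, by Lemma \ref{jacobi}. In the induced metric we have
\[
|y|\le C\eps|\log\eps|,\qquad|dx|+\delta|\nabla dx|\le C\eps/\delta .
\]
For $r\ge\eps$ the second bound follows from the bounds on $x_0$. For $r\le\eps$ it follows from the parametrisation by $(t,\zeta)$. Hence each term $y_a\,dx_b\wedge\vartheta$ of Lemma \ref{normalform} satisfies the required estimate. Over $T_0$ we have $dx_1\wedge dx_2\wedge dx_3=\pm\eps\,ds_0\wedge d\lambda\wedge d\theta$ with $s_0$ smooth, so this form is $O(\eps^3/\delta^2)$. Away from the tubes it is $O(\eps^3)$. The same bounds hold after applying $\delta\nabla$.

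Where $0\le\lambda/\eps-3\log\eps\le1$, the functions $u$ and $s$ are $O(\eps^3)$, together with their derivatives in $(t/\eps,\zeta/\eps)$. Since $W$ is Lagrangian, the error there is $O(\eps^2)$. The rest of $L$ lies in the spheres $\rho^aW$, where the error is zero.
\end{proof}

In particular, $\omega|_L$ and $d\omega|_L$ tend to zero uniformly as $M\to\infty$. So the limits in cases (2)--(4) of Lemma \ref{limits} are special Lagrangian in $\C^3$. For large $M$, the tangent planes of $L$ are close to special Lagrangian planes, and \eqref{star} orients $L$. The group $G$ preserves this orientation, since it multiplies $\omega$ and $d\omega$ by the same sign.

\subsection{The linearised equation}

Let $\mathcal B_1$ be the space of pairs $(V,\varphi)$ such that $V$ is $G$-invariant and $\psi^*\varphi=(\sgn\psi)\varphi$ for all $\psi\in G$, with the norm $\|\cdot\|_{1,1/2}$. For such a pair, also $\psi^*v=(\sgn\psi)v$. Let $\mathcal B_0$ be the space of pairs consisting of a $2$-form and a $3$-form which transform by $\sgn$, with the norm $\|\cdot\|_{0,3/2}$. Then $\mathcal F$ and $D$ map $\mathcal B_1$ to $\mathcal B_0$.

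\begin{proposition}\label{linear}
For all large odd $M$, the operator $D:\mathcal B_1\to\mathcal B_0$ is invertible, and the norm of its inverse is bounded independently of $M$.
\end{proposition}
\begin{proof}
For large $M$, the map $V\mapsto v$ is an isomorphism, and $D$ is homotopic to $D_0$ through equivariant elliptic operators. The kernel of $D_0$ consists of the harmonic $1$-forms and $3$-forms which transform by $\sgn$. Its cokernel consists of the harmonic $2$-forms and $3$-forms which transform by $\sgn$. As the Hodge star commutes with $G$, the index is zero. It therefore suffices to prove the uniform estimate
\[
\|U\|_{1,1/2}\le C\|DU\|_{0,3/2},\qquad U\in\mathcal B_1 .
\]

Suppose that it fails. Then there are $M_n\to\infty$ and $U_n$ with $\|U_n\|_{1,1/2}=1$ and $\|DU_n\|_{0,3/2}\to0$. The interior Schauder estimates give
\[
\|U_n\|_{1,1/2}\le C\big(\|DU_n\|_{0,3/2}+\sup\delta^{1/2}|U_n|\big).
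\]
So there are points $\xi_n$ at which $\delta^{1/2}|U_n|$ is bounded below by a positive constant. We apply Lemma \ref{limits} to these points. The components of $\delta(\xi_n)^{1/2}U_n$ in $g$-orthonormal frames converge locally in $C^1$, along a subsequence, to a \emph{nonzero} limit $U=(V,\varphi)$ on the limit space. In cases (1) and (2) this limit is single-valued, because $R_{2\pi\eps}\in G$ permutes the sheets of \eqref{graph} transitively. In cases (2)--(4) the lower order terms of \eqref{D} disappear under the dilation, so that $D_0(v,\varphi)=0$. We show that $U=0$ in each case.

\medskip
\textbf{Case 1.} Here $DU=0$ on $F\setminus\Lambda$ and $|U|\le Cr^{-1/2}$. The singularities are removable. Indeed, take a cut-off function which passes from $0$ to $1$ at distance about $d$ from $\Lambda$. Its gradient is $O(d^{-1})$ and is supported in a set of volume $O(d^2)$, so it contributes $O(d^{1/2})$ to the weak form of the equation. Hence $DU=0$ on $F$ in the sense of distributions, and $U$ is smooth. By Lemma \ref{kernel}, $\varphi=0$ and $V$ is given by a constant $x\in\im\mathbb H$. By \eqref{actions}, invariance under $\rho$ and $\tau$ means that $x$ commutes with $\cc$ and with $k$. As $\cc\in\R+\R i$ is not real, $x=0$.

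\medskip
\textbf{Case 2.} Here $|U|\le Cd^{-1/2}$, where $d$ is the distance to a line in $\R^3$. As in Case 1, the equation extends across the line, so the components of $v$ and $\varphi$ are harmonic functions on $\R^3$. Their mean values over balls of radius $R$ are $O(R^{-1/2})$. Hence they vanish.

\medskip
\textbf{Case 3.} Write $\varphi=f\,\mathrm{vol}$. Both $v$ and $f$ change sign under $\eta\mapsto\eta+I\pi$, and
\begin{equation}\label{decay}
|v|+|f|\le C(1+e^{\re\eta})^{-1/2}.
\end{equation}
We claim that any harmonic function $f$ with these two properties is zero. Otherwise $\sup f>0$, and by \eqref{decay} the function $\re\eta$ is bounded above along a maximising sequence. Translate in $t'$ and $\im\eta$, and also in $\re\eta$ if $\re\eta\to-\infty$. In the limit we get a harmonic function, on the same space or on a flat $\R^3$, which attains its positive maximum. It is then constant, yet it changes sign under $\eta\mapsto\eta+I\pi$. This contradiction proves the claim.

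The claim gives $\varphi=0$, so $v$ is closed and coclosed. Since $\partial_{t'}$ is parallel, $v(\partial_{t'})$ is harmonic, and it vanishes by the claim. Thus $v$ is independent of $t'$, and $v=\re(h(\eta)\,d\eta)$ for an entire function $h$. We have
\[
h(\eta+I\pi)=-h(\eta),\qquad|h(\eta)|\le C(1+e^{\re\eta})^{1/2}.
\]
By the first property, $h$ is a Laurent series in $e^\eta$ containing only odd powers. The second property excludes the positive powers as $\re\eta\to+\infty$ and the negative powers as $\re\eta\to-\infty$. So $v=0$.

\medskip
\textbf{Case 4.} The components of $v$ and $\varphi$ are bounded harmonic functions on $\R^3$, so they are constant. They change sign under the translation which is the limit of $\sigma'$. Hence they vanish.

\medskip
Each case contradicts $U\ne0$.
\end{proof}

\subsection{The exact solution}

\begin{proposition}\label{exact}
For all large odd $M$ there is a smooth $G$-invariant normal field $V$ on $L_M$ such that $e_V:L_M\to X$ is a Lagrangian embedding. It satisfies $|V|+\eps|\nabla V|\le C\eps^{3/2}|\log\eps|$.
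\end{proposition}
\begin{proof}
Write $\mathcal F(V,\varphi)=\mathcal F(0,0)+D(V,\varphi)+Q(V)$. On each ball $B(\xi,c_0\delta(\xi))$, the components of $e_V^*\omega$ and $e_V^*d\omega$ are smooth functions of the point, of $V/\delta(\xi)$ and of $\nabla V$. By bounded geometry, the derivatives of these functions are bounded uniformly in $\xi$ and $M$. Also
\[
|V|/\delta+|\nabla V|\le C\delta^{-3/2}\|V\|_{1,1/2},
\]
and the same holds for the H\"older norms. Since $\delta\ge\eps$, it follows that
\[
\|Q(V)-Q(V')\|_{0,3/2}\le C\eps^{-3/2}\big(\|V\|_{1,1/2}+\|V'\|_{1,1/2}\big)\|V-V'\|_{1,1/2},
\]
provided that $\eps^{-3/2}\|V\|_{1,1/2}$ and $\eps^{-3/2}\|V'\|_{1,1/2}$ are small. Now $\eps^2|\log\eps|=o(\eps^{3/2})$. By Lemma \ref{error} and Proposition \ref{linear}, the map
\[
(V,\varphi)\mapsto-D^{-1}\big(\mathcal F(0,0)+Q(V)\big)
\]
is therefore a contraction of a ball of radius $C\eps^2|\log\eps|$ in $\mathcal B_1$, for large $M$. Its fixed point solves $\mathcal F(V,\varphi)=0$ and satisfies the stated bound. It is a $C^{1,1/2}$ solution of a first order system which is elliptic at this solution, so it is smooth. As $V/\eps$ and $\nabla V$ tend to zero uniformly, $e_V$ is an immersion. By Lemma \ref{aux} it is Lagrangian.

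Suppose that $e_V(\xi_n)=e_V(\xi_n')$ with $\xi_n\ne\xi_n'$, for a sequence $M_n\to\infty$. The distance between $\xi_n$ and $\xi_n'$ in $X$ is then $o(\eps)$. Dilate $X$ by $1/\eps$ about $\xi_n$. By the last statement of Lemma \ref{limits}, both points eventually lie in a single small disc of $L_{M_n}$, and these discs converge smoothly to an embedded disc. On them, the dilated map $e_V$ converges in $C^1$ to the inclusion. So it is injective there for large $n$, which is a contradiction.
\end{proof}

\subsection{The topological type}

Let $E\subset\R P^3$ be the quotient by $\pm1$ of the complement in $\Sp$ of the tubes $\rho^a\{|u|<u_0/2\}$. It has $m$ boundary tori. The antipodal map acts on $T_0$ by $(t,u)\mapsto(t+\pi,-u)$. So the first homology of the boundary torus around $\gamma_0$ has a basis given by the increments
\[
\mathfrak m_0:\ (\Delta t,\Delta\arg u)=(0,2\pi),\qquad\mathfrak l_0:\ (\Delta t,\Delta\arg u)=(\pi,\pi).
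\]
Let $\mathfrak m_a,\mathfrak l_a$ be the images of these classes under $\rho^a$. We denote by $N_M$ the Dehn filling of $E$ along the slopes
\begin{equation}\label{slopes}
\mathfrak l_a+\tfrac{M-1}2\,\mathfrak m_a,\qquad a\in\Z_m .
\end{equation}

\begin{proposition}\label{top}
The group of order $M$ generated by $R_{4\pi/M}$ acts freely on $L_M$, and the quotient is $N_M$. For large $M$, the manifolds $N_M$ and $L_M$ are hyperbolic. Each commensurability class contains $L_M$ for at most finitely many $M$.
\end{proposition}
\begin{proof}
The action is free because the circle action on $X$ is free. Cut $L_M$ along the tori lying over $\partial E$. On the outer piece, which is given by \eqref{graph}, the map to $E$ sending $\Phi(\theta,y,w)$ to $\pm w$ is the quotient map of the action.

By \eqref{cut}, the inner piece around $\gamma_0$ is a graph over the solid torus $\{\lambda\le\eps\log(u_0/2)\}\subset H$. Its quotient is again a solid torus. By Lemma \ref{wings}, its meridian has $(\Delta\theta,\Delta t)=(2\pi,\pi)$. On its boundary we have $\arg u=M\theta/2$. So the meridian projects to a curve with $(\Delta t,\Delta\arg u)=(\pi,M\pi)$. This is the primitive class $\mathfrak l_0+\frac{M-1}2\mathfrak m_0$, which is therefore the filling slope. The other pieces are images of this one under $\rho$.

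By (T1), $\Sp\setminus\Lambda$ is a finite cover of the hyperbolic manifold $\Sp\setminus K_{\ell/m}$. It is also a double cover of the interior of $E$. The slopes \eqref{slopes} tend to infinity with $M$. By (T2), $E$ is hyperbolic, $N_M$ is hyperbolic for large $M$, and the volumes of the $N_M$ converge to that of $E$ without reaching it. By (T3), no commensurability class contains $N_M$ for infinitely many $M$. Finally, $L_M$ is a finite cover of $N_M$.
\end{proof}

\begin{proposition}\label{qhs}
If the knot $K_{\ell/m}$ is fibred, then $L_M$ is a rational homology sphere for every large prime $M$.
\end{proposition}
\begin{proof}
The meridians $\mathfrak m_a$ form a basis of $H_1(E;\Q)$. In this basis, the matrix of the classes \eqref{slopes} is a fixed matrix plus $\frac{M-1}2$ times the identity. So $H_1(N_M;\Q)=0$ for large $M$.

By Lemma \ref{jacobi}, the map $P^2/|P|^2$ descends to $\Sp\setminus K_{\ell/m}$. It has degree $\pm1$ on a meridian of the knot, so it is homotopic to the fibration. Hence $P/|P|$ is homotopic to a fibration of $\Sp\setminus\Lambda$. Let $h$ be the action of its monodromy on the first rational homology of the fibre.

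The graph \eqref{graph} over $\Sp\setminus\Lambda$ is the $M$-fold cyclic cover determined by $P/|P|$. Its first rational homology is $\Q\oplus\operatorname{coker}(h^M-1)$. If $M$ is a large prime, no primitive $M$-th root of unity is an eigenvalue of $h$, so $h^M-1$ and $h-1$ have the same image. The deck group $\Z_M$ then acts trivially on this homology group.

Up to homotopy equivalence, this cover is a double cover of the outer piece of $L_M$, and $L_M$ is obtained from that piece by attaching solid tori. So its first rational homology maps equivariantly onto $H_1(L_M;\Q)$. Thus $\Z_M$ acts trivially on $H_1(L_M;\Q)$, and $H_1(L_M;\Q)=H_1(N_M;\Q)=0$.
\end{proof}

\section{Conclusion}\label{conclusion}

Propositions \ref{exact} and \ref{top} give the first theorem.

\begin{theorem}\label{main}
Let $K_{\ell/m}$ be a hyperbolic two-bridge knot. Let $\Lambda\subset\Sp$ be the associated link of $m$ great circles and let $E$ be the exterior of $\Lambda/\{\pm1\}$ in $\R P^3$. For every sufficiently large odd integer $M$, the nearly K\"ahler $\nks$ contains a closed connected embedded Lagrangian submanifold $\mathcal L_M$ with the following properties.
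\begin{enumerate}
\item It is invariant under the free action of $\Z_M$ generated by
\[
(p,q)\mapsto(e^{2\pi i/M}pe^{2\pi i/M},\ qe^{2\pi i/M}).
\]
\item The quotient $\mathcal L_M/\Z_M$ is the Dehn filling of $E$ along the slopes $\mathfrak l_a+\frac{M-1}2\mathfrak m_a$, $a\in\Z_m$.
\item It is diffeomorphic to a closed hyperbolic $3$-manifold.
\end{enumerate}
The manifolds $\mathcal L_M$ lie in infinitely many commensurability classes.
\end{theorem}

The figure-eight knot $K_{2/5}$ is hyperbolic and fibred. Applying Proposition \ref{qhs} to it gives the second theorem.

\begin{theorem}\label{second}
Infinitely many pairwise incommensurable hyperbolic rational homology $3$-spheres embed as Lagrangian submanifolds of the nearly K\"ahler $\nks$. Each of them is thus an embedded minimal submanifold, and is the link of a coassociative cone with an isolated singularity in the $G_2$-cone over $\nks$.
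\end{theorem}

\begin{remark}
The word hyperbolic refers to the diffeomorphism type. The induced metric does not have constant curvature, in accordance with \cite{DVW}. The proof gives no explicit lower bound for $M$, and it does not decide whether every closed orientable $3$-manifold admits a Lagrangian embedding in $\nks$.
\end{remark}

\end{document}
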